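\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\Hy}{\mathbb H}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Total mean curvature and hyperbolic fill-ins]{Total mean curvature, convex hyperbolic fill-ins, and a Brown--York mass in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

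\begin{abstract}
Given a closed orientable surface with an arbitrary Riemannian metric, we maximize the total mean curvature, less an explicit multiple of $\int R_-^{3/2}$, over all compact orientable mean-convex 3-manifolds that it bounds. Neither the topology nor the scalar curvature $R$ of the competitors is restricted. When the multiple is small enough in terms of the Gauss curvature, we prove that the supremum is attained and that every maximizer is a hyperbolic manifold with convex boundary. On a fixed manifold of hyperbolic type, the unique maximizer is the metric of Labourie and Schlenker. This gives a sharp Shi--Tam inequality, and a Brown--York mass with rigidity, for boundaries of every genus.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $(\Omega,g)$ be a compact Riemannian 3-manifold whose boundary $\Sigma$ is a sphere of positive Gauss curvature. Then $\Sigma$ is isometric to the boundary of a unique convex body in $\mathbb R^3$. If $H_0$ is the mean curvature of that body and $H_g$ is the mean curvature of $\Sigma$ in $\Omega$, the quasi-local mass of Brown and York \cite{BY} is
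\[
\frac1{8\pi}\int_\Sigma (H_0-H_g)\,d\sigma .
\]
Its sign was determined by Shi and Tam.

\begin{thm}[\cite{ST}]\label{thm-ST}
In this setting, if $\Omega$ is connected, $R(g)\ge0$ and $H_g>0$, then $\int_\Sigma H_g\,d\sigma\le\int_\Sigma H_0\,d\sigma$. Equality holds only for the convex body.
\end{thm}

Thus the convex body solves a variational problem. Mantoulidis and Miao \cite{MM} posed that problem for an arbitrary closed surface $(\Sigma,\gamma)$. They defined $\Lambda_{(\Sigma,\gamma)}$ as the supremum of $\frac1{8\pi}\int_\Sigma H_g\,d\sigma$ over mean-convex fill-ins with $R(g)\ge0$, and used it in place of the reference term of the Brown--York mass. They showed that $\Lambda_{(\Sigma,\gamma)}$ is finite for spheres and that a maximizer, if there is one, is flat. They also asked what happens in higher genus.

Finiteness, conjectured in all dimensions by Gromov \cite{Gr4}, has since been proved in wide generality by Shi--Wang--Wei \cite{SWW}, B\"ar \cite{Bar1} and Frenck--Hanke--Hirsch \cite{FHH}; see \cite{YW} for flat tori. It can fail without a lower bound on $H_g$ \cite{Bar2,ZW}. For a general boundary metric these results neither identify the supremum nor produce a maximizer. In genus two or more, the Gauss equation rules out any flat convex reference manifold.

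\begin{ques}\label{ques}
Is there an inequality like Theorem \ref{thm-ST} that holds for an arbitrary closed surface $(\Sigma,\gamma)$ and is sharp for every $\gamma$? What are the extremal manifolds?
\end{ques}

We answer this question, with hyperbolic reference manifolds in place of flat ones.

\subsection{Variational results}

Throughout, $\Sigma$ is a closed orientable surface, possibly disconnected, and $\gamma$ is a smooth metric on it with Gauss curvature $K$. We fix $\kappa>0$ with
\begin{equation}\label{eq-K}
K>-\kappa^2 .
\end{equation}
Every $\gamma$ satisfies \eqref{eq-K} for large $\kappa$. Mean curvature is the trace of the second fundamental form for the outward normal, so the Euclidean unit ball has $H=2$. We write $R_-=\max\{-R,0\}$.

\begin{df}[Fill-ins]
Let $\FF_{(\Sigma,\gamma)}$ be the class of compact orientable Riemannian 3-manifolds $(\Omega,g)$ without closed components, together with an isometry of $\p\Omega$ with $(\Sigma,\gamma)$, such that $H_g\ge0$. Let $\HH^\kappa_{(\Sigma,\gamma)}$ be the subclass of those with sectional curvature $-\kappa^2$ and strictly convex boundary.
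\end{df}

No condition is imposed on the scalar curvature. It enters through the functional
\begin{equation}\label{eq-E}
E_\kappa(\Omega,g)=\int_\Sigma H_g\,d\sigma-\frac2\kappa\int_\Omega\Big(\frac{R(g)_-}{6}\Big)^{3/2}dV_g .
\end{equation}
If $R(g)\ge0$, this is the total mean curvature. If $R(g)\ge-6\kappa^2$, then
\begin{equation}\label{eq-EV}
E_\kappa(\Omega,g)\ge\int_\Sigma H_g\,d\sigma-2\kappa^2\Vol(\Omega,g),
\end{equation}
with equality when $R(g)\equiv-6\kappa^2$. We set
\[
\Lambda^\kappa_{(\Sigma,\gamma)}=\frac1{8\pi}\sup\big\{E_\kappa(\Omega,g)\ :\ (\Omega,g)\in\FF_{(\Sigma,\gamma)}\big\}.
\]

\begin{thm}[Attainment and rigidity]\label{thm-main}
Under \eqref{eq-K}, the supremum $\Lambda^\kappa_{(\Sigma,\gamma)}$ is finite and attained, and every maximizer belongs to $\HH^\kappa_{(\Sigma,\gamma)}$. In particular,
\[
8\pi\Lambda^\kappa_{(\Sigma,\gamma)}=\max_{(M,g_0)\in\HH^\kappa_{(\Sigma,\gamma)}}\Big(\int_\Sigma H_0\,d\sigma-2\kappa^2\Vol(M,g_0)\Big),
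\]
where $H_0$ is the mean curvature of $\Sigma$ in $(M,g_0)$.
\end{thm}

The class $\HH^\kappa_{(\Sigma,\gamma)}$ is well understood. Call a compact connected orientable 3-manifold with nonempty boundary \emph{of hyperbolic type} if its interior carries a complete convex cocompact hyperbolic metric. Handlebodies of every genus are examples. The following solution of the Weyl problem is due to Pogorelov for the ball, and to Labourie (existence) and Schlenker (the full statement) in general.

\begin{thm}[\cite{Pog,Lab,Sch}]\label{thm-LS}
If $M$ is of hyperbolic type, every smooth metric on $\p M$ with $K>-\kappa^2$ is induced by a metric on $M$ of curvature $-\kappa^2$ with strictly convex boundary. This metric is unique up to isometry.
\end{thm}

Our second result says that each of these metrics is a global maximizer in its own topological class.

\begin{thm}[Comparison]\label{thm-comp}
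Let $(M,g_0)\in\HH^\kappa_{(\Sigma,\gamma)}$ be connected and let $(\Omega,g)\in\FF_{(\Sigma,\gamma)}$. Suppose that the identity of $\Sigma$ extends to a continuous map $\Omega\to M$. Then
\begin{equation}\label{eq-comp}
\int_\Sigma H_g\,d\sigma-\frac2\kappa\int_\Omega\Big(\frac{R(g)_-}{6}\Big)^{3/2}dV_g\ \le\ \int_\Sigma H_0\,d\sigma-2\kappa^2\Vol(M,g_0).
\end{equation}
If equality holds, then $(\Omega,g)\in\HH^\kappa_{(\Sigma,\gamma)}$ and $H_g=H_0$. When $\Omega=M$, equality holds only if $g$ is isometric to $g_0$.
\end{thm}

In two cases the maximizer can be named.

\begin{cor}\label{cor-ex}
\begin{enumerate}
\item[(a)] If $\Sigma$ is a sphere, the unique maximizer is the convex body in $\Hy^3_{-\kappa^2}$ bounded by $(\Sigma,\gamma)$.
\item[(b)] If $(\Sigma,\gamma)$ is a flat torus whose shortest closed geodesic has length $\lambda$, then
\[
8\pi\Lambda^\kappa_{(\Sigma,\gamma)}=|\Sigma|\sqrt{\kappa^2+4\pi^2/\lambda^2}.
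\]
The maximizers are the tubes about a closed geodesic whose meridian has length $\lambda$.
\end{enumerate}
\end{cor}

\begin{rem}
For orientable fill-ins with $R(g)\ge0$, Theorem \ref{thm-main} gives
\[
\int_\Sigma H_g\,d\sigma<8\pi\Lambda^\kappa_{(\Sigma,\gamma)}
\]
in every genus. For spheres, \cite{MM} bounds the left side by a weighted integral of $H_0$ that is at least $\int_\Sigma H_0\,d\sigma$, using \cite{WY,ST2}. Corollary \ref{cor-ex}(a) removes the weight and subtracts the volume term. We do not determine the original invariant $\Lambda_{(\Sigma,\gamma)}$ when $K$ changes sign; for that invariant we obtain only an upper bound.
\end{rem}

\subsection{Quasi-local mass}

The maximizers provide a reference term for every boundary.

\begin{thm}[The mass $\m_\kappa$]\label{thm-mass}
Let $(\Omega,g)\in\FF_{(\Sigma,\gamma)}$ have $R(g)\ge-6\kappa^2$. Choose a maximizer $(M,g_0)$ in Theorem \ref{thm-main}, and put
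\[
\m_\kappa(\Sigma;\Omega)=\frac1{8\pi}\int_\Sigma(H_0-H_g)\,d\sigma+\frac{\kappa^2}{4\pi}\big(\Vol(\Omega,g)-\Vol(M,g_0)\big).
\]
Then:
\begin{enumerate}
\item[(a)] $\m_\kappa(\Sigma;\Omega)$ does not depend on the choice of maximizer;
\item[(b)] $\m_\kappa(\Sigma;\Omega)\ge0$;
\item[(c)] $\m_\kappa(\Sigma;\Omega)=0$ if and only if $(\Omega,g)$ is itself a maximizer.
\end{enumerate}
If $\Omega$ is of hyperbolic type, one may instead take for $g_0$ the metric on $M=\Omega$ given by Theorem \ref{thm-LS}. The resulting quantity is nonnegative, and it vanishes if and only if $g$ has constant curvature $-\kappa^2$.
\end{thm}

There is a counterpart at infinity. Take $\kappa=1$. Let $\widehat M$ be the complete hyperbolic extension of a connected $(M,g_0)\in\HH^1_{(\Sigma,\gamma)}$, let $t=\dist(\cdot,M)$, and let $M_T=\{t\le T\}$.

\begin{thm}[Mass at infinity]\label{thm-inf}
Let $g=g_0+h$ be a metric on $\widehat M$ with $R(g)\ge-6$ and $|h|+|\nabla h|+|\nabla^2h|=O(e^{-\tau t})$ for some $\tau>1$. Then
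\[
\liminf_{T\to\infty}\Big(\int_{\p M_T}(\dv h-d\tr h)(\p_t)\,d\sigma+4\Vol(M_T,g)-4\Vol(M_T,g_0)\Big)\ge0 .
\]
Here norms, derivatives, traces and $d\sigma$ are taken with respect to $g_0$.
\end{thm}

The quantity in Theorem \ref{thm-inf} is the volume-renormalized mass of Dahl, Kr\"oncke and McCormick \cite{DKM}. They proved that it is nonnegative for $\widehat M=\Hy^3$, building on the volume comparison of Brendle and Chodosh \cite{BC}. Perturbative results appear in \cite{HJS,DKM}.

\begin{rem}
The proofs combine several known tools. We attach an exterior region by Bartnik's quasi-spherical method \cite{Bartnik}, as Shi--Tam \cite{ST} and Wang--Yau \cite{WY} did. Our monotone quantity has a volume term and no weight; on hyperbolic manifolds it is a multiple of the dual volume studied in \cite{Maz}. In place of the positive mass theorem we use Perelman's volume bound for closed 3-manifolds. Agol, Storm and Thurston \cite{AST} applied that bound to manifolds with minimal boundary by doubling. Here we close up the manifold by a theorem of Brooks \cite{Brooks}. The exchange of tubes in Lemma \ref{lem-systole} is modelled on the comparison of tubes and cusps by Agol and Dunfield in \cite{AST}.
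\end{rem}

\subsection*{Organization of the paper}
Section \ref{sec-lemmas} contains the smoothing, extending, closing and reducing lemmas. Theorem \ref{thm-comp} is proved in Section \ref{sec-comp}. Theorem \ref{thm-main} and Corollary \ref{cor-ex} are proved in Section \ref{sec-sup}, and Theorems \ref{thm-mass} and \ref{thm-inf} in Section \ref{sec-mass}.

\section{Technical lemmas}\label{sec-lemmas}

Since $E_1(\Omega,\kappa^2g)=\kappa E_\kappa(\Omega,g)$, we assume from now on that $\kappa=1$. We write $E$, $\FF$, $\HH$ for $E_1$, $\FF_{(\Sigma,\gamma)}$, $\HH^1_{(\Sigma,\gamma)}$, and we set
\[
I(\Omega,g)=\int_\Omega\big(R(g)_-/6\big)^{3/2}dV_g .
\]
The simplicial volume of a compact oriented manifold $N$, relative to its boundary, is denoted by $\|N\|$. If $N$ is a closed hyperbolic 3-manifold, then $\Vol(N)=v_3\|N\|$, where $v_3$ is the volume of the regular ideal tetrahedron \cite{Gr82}. We use two further facts about it.

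\begin{thm}[Perelman \cite{Per}; see {\cite[\S93]{KL}} and \cite{AST}]\label{thm-Per}
Every metric with $R\ge-6$ on a closed orientable 3-manifold $N$ has volume at least $v_3\|N\|$.
\end{thm}

\begin{thm}[Gromov \cite{Gr82}; see \cite{BBF}]\label{thm-add}
Let an oriented manifold $N$ be obtained from compact oriented 3-manifolds $N_i$, bounded by spheres and tori, by gluing boundary components in pairs. Then $\|N\|\le\sum\|N_i\|$. Equality holds if every glued component is $\pi_1$-injective in the piece that it bounds.
\end{thm}

Theorem \ref{thm-Per} has a standard integral form: every metric $g$ on a closed orientable 3-manifold $N$ satisfies
\begin{equation}\label{eq-Per}
I(N,g)\ge v_3\|N\| .
\end{equation}
To see this, we may assume that $N$ is connected and $\|N\|>0$. By scaling, Theorem \ref{thm-Per} excludes metrics with $R\ge0$. So $g$ is conformal to a metric $g'$ with $R(g')=-6$, and the Yamabe constant of $[g]$ is $-6\Vol(N,g')^{2/3}$. By H\"older's inequality this constant is at least $-\|R(g)_-\|_{L^{3/2}}$. Hence $I(N,g)\ge\Vol(N,g')\ge v_3\|N\|$.

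\begin{lemma}[Smoothing]\label{lem-smooth}
Let a compact 3-manifold be assembled from smooth Riemannian pieces by isometries between boundary components. Suppose that along each seam the two outward mean curvatures have nonnegative sum. Then for every $\varepsilon>0$ there is a smooth metric which agrees with the given one outside the $\varepsilon$-neighborhood of the seams, and for which $I$ exceeds the sum of its values on the pieces by at most $\varepsilon$.
\end{lemma}

\begin{proof}
By \cite[Proposition 3.1]{Miao} there are $C^2$ metrics that converge uniformly to the given one, agree with it outside shrinking neighborhoods of the seams, and have scalar curvature bounded below by a fixed constant. The contribution of these neighborhoods to $I$ tends to zero. Finally, approximate in $C^2$ by smooth metrics.
\end{proof}

Now let $(M,g_0)\in\HH$. We recall some standard facts \cite{CEG}. The universal cover of each component of $M$ develops onto a convex subset of $\Hy^3$. Thus $M$ lies in a complete convex cocompact manifold $\widehat M$, and
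\[
\widehat M\setminus\Int M=\Sigma\times[0,\infty),\qquad g_0=dt^2+\gamma_t .
\]
Write $\Sigma_t=\Sigma\times\{t\}$, and let $A_t,H_t,K_t,\Delta_t,d\sigma_t$ be its shape operator, mean curvature, Gauss curvature, Laplacian and area element. Then
\[
\p_tA_t=1-A_t^2,\qquad K_t+1=\det A_t>0,\qquad\p_t\,d\sigma_t=H_t\,d\sigma_t .
\]
As $t\to\infty$ we have $H_t\to2$ and $K_t\to0$ uniformly, and $|\Sigma_t|=O(e^{2t})$.

For a positive function $u$ on $\Sigma\times[0,\infty)$, put $g_u=u^2dt^2+\gamma_t$. The mean curvature of $\Sigma_t$ in $g_u$, for the normal in the direction $\p_t$, is $H_t/u$. The variation formula for mean curvature and the Gauss equation give
\begin{equation}\label{eq-R}
\tfrac12R(g_u)=K_t-\frac{K_t+3}{u^2}+\frac{H_t\,\p_tu}{u^3}-\frac{\Delta_tu}{u}.
\end{equation}

\begin{lemma}[Extending]\label{lem-ext}
Let $H$ be a smooth positive function on $\Sigma$. There is a smooth positive $u$ with $R(g_u)=-6$, $H_0/u(\cdot,0)=H$ and $|u-1|\le Ce^{-5t/2}$. It satisfies
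\begin{equation}\label{eq-local}
\p_t\Big(\frac{H_t}{u}\,d\sigma_t\Big)=\Big(\frac{K_t+1}{u}+(K_t+3)u-\Delta_tu\Big)d\sigma_t
\end{equation}
and
\begin{equation}\label{eq-vol}
2\int_0^\infty\!\!\int_\Sigma(u-1)\,d\sigma_t\,dt=\int_\Sigma(H_0-H)\,d\sigma-D(H),
\end{equation}
where
\[
D(H)=\int_0^\infty\!\!\int_\Sigma(K_t+1)\frac{(u-1)^2}{u}\,d\sigma_t\,dt\ \ge0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq-R}, the condition $R(g_u)=-6$ is the parabolic equation
\begin{equation}\label{eq-QS}
H_t\,\p_tu=u^2\Delta_tu+(K_t+3)(u-u^3).
\end{equation}
Let $b(t)=\min_\Sigma(K_t+3)/H_t$. This is positive and tends to $3/2$. The functions
\[
y_c(t)=\Big(1+c\,e^{-2\int_0^tb}\Big)^{-1/2},\qquad c>-1,
\]
solve $y'=b(y-y^3)$. They are subsolutions of \eqref{eq-QS} for $c\ge0$ and supersolutions for $c\le0$. The initial value $H_0/H$ lies between two of them, so by the maximum principle the solution does too. The equation therefore stays uniformly parabolic on bounded time intervals, and standard estimates give a smooth solution for all $t$. The barriers also give $|u-1|\le Ce^{-5t/2}$.

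We have $\p_tH_t+H_t^2=2+2\det A_t=2(K_t+2)$. Together with \eqref{eq-QS}, this gives \eqref{eq-local}. Integrating over $\Sigma$,
\[
\frac d{dt}\int_\Sigma\frac{H_t}u\,d\sigma_t-2\int_\Sigma u\,d\sigma_t=\int_\Sigma(K_t+1)\Big(u+\frac1u\Big)d\sigma_t .
\]
Subtract the same identity for the solution $u\equiv1$, and integrate over $[0,T]$. The boundary term $\int_\Sigma H_T(u^{-1}-1)\,d\sigma_T$ is $O(e^{-T/2})$, so letting $T\to\infty$ gives \eqref{eq-vol}.
\end{proof}

\begin{lemma}[Closing]\label{lem-close}
Let $(W,g_0)$ be a compact connected orientable hyperbolic 3-manifold with nonempty, smooth, strictly convex boundary. There are hyperbolic metrics $g_j\to g_0$ in $C^\infty(W)$ such that each $(W,g_j)$ embeds isometrically and $\pi_1$-injectively in a closed orientable hyperbolic 3-manifold.
\end{lemma}

\begin{proof}
Let $\rho$ be the holonomy of $g_0$. Brooks \cite{Brooks} proved that a convex cocompact Kleinian group has arbitrarily small quasiconformal deformations that are contained in cocompact lattices. If the image of $\rho$ is trivial or cyclic, we apply this to a Schottky group containing it. In all cases we get faithful representations $\rho_j\to\rho$ whose images lie in cocompact lattices of $\mathrm{PSL}_2(\mathbb C)$.

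By the Ehresmann--Thurston principle \cite[\S I.1.7]{CEG}, the $\rho_j$ are the holonomies of hyperbolic metrics $g_j\to g_0$ on $W$. For large $j$ the boundary is still strictly convex. Hence $(W,g_j)$ embeds in $\Hy^3/\Gamma$, where $\Gamma=\rho_j(\pi_1W)$.

Fix such a $j$ and a cocompact lattice $G\supset\Gamma$. Choose a compact set $C\subset\Hy^3$ that projects onto $W$. The set
\[
S=\{\alpha\in G\setminus\Gamma:\ \alpha C\cap C\ne\emptyset\}
\]
is finite. It suffices to find a torsion-free subgroup $G'\supset\Gamma$ of finite index in $G$ that misses $S$, since then $W$ embeds in $\Hy^3/G'$.

By Agol's theorem \cite{Agol}, every finitely generated subgroup of $G$ is separable. Consequently $G$ injects into its profinite completion $\widehat G$, the closure $\overline\Gamma\subset\widehat G$ meets $G$ in $\Gamma$, and $\overline\Gamma$ is the profinite completion of $\Gamma$. Fundamental groups of compact 3-manifolds are good in the sense of Serre \cite{AFW}; that is, profinite completion preserves their cohomology with finite coefficients. As $W$ is aspherical, $\overline\Gamma$ has finite cohomological dimension and so is torsion-free.

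The lattice $G$ has finitely many conjugacy classes of nontrivial torsion elements. Their conjugacy classes in $\widehat G$, together with $S$, form a compact set disjoint from $\overline\Gamma$. This set is also disjoint from $\overline\Gamma U$ for some open normal subgroup $U\subset\widehat G$. Take $G'=G\cap\overline\Gamma U$.
\end{proof}

The topology of a competitor will enter only through the next notion.

\begin{df}[Domination]
Let $\Omega$ and $M$ be compact 3-manifolds with boundary $\Sigma$, oriented so that they induce the same orientation on $\Sigma$. Consider closed oriented hyperbolic 3-manifolds $N\supset M$ in which the components of $M$ are $\pi_1$-injective and lie in distinct components. Put
\[
N_\Omega=(N\setminus\Int M)\cup_\Sigma\Omega .
\]
We say that $\Omega$ \emph{dominates} $M$ if $\|N_\Omega\|\ge\|N\|$ for every such $N$.
\end{df}

\begin{lemma}[Reducing]\label{lem-red}
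Let $\Omega$ be a compact orientable 3-manifold with boundary $\Sigma$ and no closed components.
\begin{enumerate}
\item[(a)] Let $M$ be compact, connected and orientable with $\p M=\Sigma$. If the identity of $\Sigma$ extends to a map $\Omega\to M$, then $\Omega$ dominates $M$ for suitable orientations.
\item[(b)] $\Omega$ dominates some $M$ all of whose components are of hyperbolic type.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map sends the relative fundamental class of each component of $\Omega$ to a multiple of $[M,\Sigma]$. Taking boundaries shows that $\Omega$ is connected and that the multiple is $\pm1$. We choose orientations to make it $1$; they then agree on $\Sigma$. Extending by the identity gives a map $N_\Omega\to N$ of degree one, so $\|N_\Omega\|\ge\|N\|$.

(b) Cut $\Omega$ along spheres and cap off, as in the prime decomposition, to get irreducible manifolds. Each sphere in $\Sigma$ then bounds a ball. Let $\Omega'$ be the union of the resulting manifolds that have boundary. For any $N$, the manifold $N_\Omega$ is obtained from $N_{\Omega'}$ and some closed manifolds by connected sums, possibly of a component with itself. Theorem \ref{thm-add} gives $\|N_\Omega\|\ge\|N_{\Omega'}\|$. So we may assume that every component of $\Omega$ is irreducible.

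Leave the components that are balls or solid tori as they are. In the others, every boundary torus is incompressible. Cut them along a maximal family of disjoint, pairwise nonparallel, incompressible tori in the interior, allowing boundary-parallel ones. Such a family is finite by Haken's theorem. Let $Z$ be the union of the pieces that do not meet $\Sigma$. Each remaining piece $Y$ is of one of three kinds.
\begin{enumerate}
\item[(i)] $Y$ is a ball or a solid torus. Put $M_Y=Y$.
\item[(ii)] $Y$ is a collar of a torus in $\Sigma$. Fill its other boundary torus to get a solid torus $M_Y$.
\item[(iii)] $Y$ is irreducible, meets $\Sigma$ in surfaces of genus at least two, and every incompressible torus in $Y$ is boundary-parallel.
\end{enumerate}
In case (iii), $Y$ is not Seifert fibered. By Thurston's hyperbolization theorem \cite{Kap}, its interior has a geometrically finite hyperbolic metric whose only cusps are rank-two cusps at the boundary tori. By the hyperbolic Dehn filling theorem for such manifolds \cite{Comar,Brom}, filling these tori along sufficiently long slopes gives a manifold $M_Y$ of hyperbolic type in which the cores of the added solid tori are closed geodesics.

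Let $M=\bigsqcup M_Y$, and let $L\subset M$ be the link formed by the cores added in (ii) and (iii). Every component of $L$ is homotopically nontrivial in $M$.

Given $N\supset M$ as in the definition, let $X$ be the exterior of $L$ in $N$. We claim that $\p X$ is incompressible in $X$. A compressing disk with non-meridional boundary would make a nonzero power of a component of $L$ trivial in $\pi_1N$. This is impossible, as $M$ is $\pi_1$-injective and $\pi_1N$ is torsion-free. A compressing disk with meridional boundary would give a sphere in $N$ that meets a component of $L$ once. This is impossible, as $\pi_2N=0$.

Now $N_\Omega$ is obtained by gluing $X\sqcup Z$ along incompressible tori, while $N$ is obtained from $X$ by attaching solid tori, which have zero simplicial volume. Theorem \ref{thm-add} gives
\[
\|N_\Omega\|=\|X\|+\|Z\|\ge\|X\|\ge\|N\|. \qedhere
\]
\end{proof}

\section{Comparison with a prescribed hyperbolic fill-in}\label{sec-comp}

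In this section $(\Omega,g)\in\FF$, $(M,g_0)\in\HH$, and $\Omega$ dominates $M$. Neither manifold is assumed to be connected. We write
\[
M_T=M\cup(\Sigma\times[0,T]),\qquad\Omega_T=\Omega\cup(\Sigma\times[0,T]).
\]

\begin{prop}[Inequality]\label{prop-ineq}
We have $E(\Omega,g)\le E(M,g_0)$. If $H_g>0$, then
\begin{equation}\label{eq-deficit}
E(\Omega,g)+D(H_g)\le E(M,g_0).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $\tilde g$ be a smooth metric on $\Omega_S$ that equals $g_0$ near $\Sigma_S$. We show that
\begin{equation}\label{eq-compact}
I(\Omega_S,\tilde g)\ge\Vol(M_S,g_0).
\end{equation}
Apply Lemma \ref{lem-close} to each component of $M_S$. This gives metrics $g_j\to g_0$ on $M_S$ and isometric embeddings of $(M_S,g_j)$ in closed hyperbolic manifolds $N_j$, which we orient compatibly with $M$.

Fix a cutoff function $\chi$ that equals $1$ near $\Sigma_S$ and is supported in a collar where $\tilde g=g_0$. The metrics $\tilde g_j=\tilde g+\chi(g_j-g_0)$ converge smoothly to $\tilde g$ on $\Omega_S$. They also join smoothly to the hyperbolic metric of $N_j\setminus M_S$. The closed manifold formed in this way is homeomorphic to $(N_j)_\Omega$. By \eqref{eq-Per} and domination,
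\[
I(\Omega_S,\tilde g_j)+\Vol(N_j)-\Vol(M_S,g_j)\ge v_3\|(N_j)_\Omega\|\ge v_3\|N_j\|=\Vol(N_j).
\]
The volume of $N_j$ cancels. Letting $j\to\infty$ proves \eqref{eq-compact}.

\emph{Step 2.} Assume $H_g>0$, and take $u$ from Lemma \ref{lem-ext} with $H=H_g$. For large $T$, put
\[
\delta=\max_\Sigma|u(\cdot,T)-1|=O(e^{-5T/2}).
\]
Fix a smooth $\zeta:[0,1]\to[0,1]$ equal to $1$ near $0$ and to $0$ near $1$, and let $v(t)=1+\delta\zeta(t-T)$. Equip $\Omega_{T+1}$ with
\[
g\ \text{ on }\Omega,\qquad g_u\ \text{ on }\Sigma\times[0,T],\qquad g_v\ \text{ on }\Sigma\times[T,T+1].
\]
Along $\Sigma_0$, the mean curvatures in the direction $\p_t$ agree. Along $\Sigma_T$, the inner one is $H_T/u$ and the outer one is $H_T/(1+\delta)$, which is no larger. So Lemma \ref{lem-smooth} applies, and \eqref{eq-compact} with $S=T+1$ holds for this piecewise smooth metric.

By \eqref{eq-R}, $R(g_v)=-6+O(\delta)$ uniformly in $T$. The last piece therefore contributes its $g_0$-volume to $I$, up to an error $O(\delta e^{2T})=O(e^{-T/2})$. The middle piece contributes its $g_u$-volume. Hence
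\[
I(\Omega,g)+\int_0^T\!\!\int_\Sigma(u-1)\,d\sigma_t\,dt+O(e^{-T/2})\ge\Vol(M,g_0).
\]
Let $T\to\infty$ and use \eqref{eq-vol}. This gives
\[
2I(\Omega,g)+\int_\Sigma(H_0-H_g)\,d\sigma-D(H_g)\ge2\Vol(M,g_0),
\]
which is \eqref{eq-deficit}.

\emph{Step 3.} If only $H_g\ge0$, choose a smooth function $w$ on $\Omega$ with $w=0$ and $\p_\nu w=1$ on $\Sigma$. For small $\varepsilon>0$, the metric $g^\varepsilon=(1+\varepsilon w)^4g$ induces $\gamma$ and has mean curvature $H_g+4\varepsilon>0$. Since $E(\Omega,g^\varepsilon)\to E(\Omega,g)$, the inequality follows from Step 2.
\end{proof}

\begin{prop}[Rigidity]\label{prop-rigid}
If $E(\Omega,g)=E(M,g_0)$, then $H_g=H_0$ and $(\Omega,g)\in\HH$.
\end{prop}

\begin{proof}
Let $g^\varepsilon$ be as in Step 3, and let $u_\varepsilon$ be the solution given by Lemma \ref{lem-ext} for $H=H_g+4\varepsilon$. By \eqref{eq-deficit}, $D(H_g+4\varepsilon)\to0$. Hence
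\[
\frac{(u_\varepsilon-1)^2}{u_\varepsilon}=u_\varepsilon+\frac1{u_\varepsilon}-2\longrightarrow0\quad\text{in }L^1(\Sigma\times[0,1]).
\]
By the Cauchy--Schwarz inequality, both $u_\varepsilon$ and $1/u_\varepsilon$ tend to $1$ in this space. Given $\varphi\in C^\infty(\Sigma)$, test \eqref{eq-local} against $\psi=(1-t)\varphi$:
\begin{multline*}
-\int_\Sigma\varphi\,(H_g+4\varepsilon)\,d\sigma\\
=\int_0^1\!\!\int_\Sigma\Big(\frac{H_t\,\p_t\psi+(K_t+1)\psi}{u_\varepsilon}+u_\varepsilon\big((K_t+3)\psi-\Delta_t\psi\big)\Big)d\sigma_t\,dt .
\end{multline*}
The right side converges to its value for $u\equiv1$, which is $-\int_\Sigma\varphi H_0\,d\sigma$. Thus $H_g=H_0>0$.

It follows that every metric near $g$ that induces $\gamma$ belongs to $\FF$. By Proposition \ref{prop-ineq}, $g$ maximizes $E$ among these metrics. The function $x\mapsto x_-^{3/2}$ is $C^1$, so we may differentiate. Put $s=(R(g)_-/6)^{1/2}$; this function is continuous and satisfies $sR(g)=-6s^3$. For every symmetric 2-tensor $h$ that vanishes on $T\Sigma\times T\Sigma$,
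\begin{equation}\label{eq-var}
0=\int_\Sigma H'(h)\,d\sigma+\int_\Omega\Big(\frac s2R'(h)-s^3\tr h\Big)dV_g .
\end{equation}

First take $h=\phi g$ with $\phi|_\Sigma=0$. Then $H'(h)=\p_\nu\phi$ and $R'(h)=-2\Delta\phi-R(g)\phi$. The terms of order zero in \eqref{eq-var} cancel, leaving
\[
\int_\Omega(1-s)\,\Delta\phi\,dV_g=0 .
\]
As $\Omega$ has no closed component, $\Delta\phi$ can be any smooth function. So $s\equiv1$.

Next take $h$ with compact support in the interior. Then \eqref{eq-var} reads
\[
\int_\Omega\langle\Ric+2g,h\rangle\,dV_g=0 .
\]
So $\Ric=-2g$, and $g$ is hyperbolic. By the Gauss equation, the shape operator of $\Sigma$ has determinant $K+1>0$. Its trace $H_0$ is positive, so the boundary is strictly convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comp}]
By Lemma \ref{lem-red}(a), $\Omega$ dominates $M$. Apply Propositions \ref{prop-ineq} and \ref{prop-rigid}. The last assertion follows from the uniqueness in Theorem \ref{thm-LS}.
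\end{proof}

\section{The supremum over all fill-ins}\label{sec-sup}

Let $(\Omega,g)\in\FF$. By Lemma \ref{lem-red}(b) and Theorem \ref{thm-LS}, $\Omega$ dominates some $(M,g_0)\in\HH$. Proposition \ref{prop-ineq} then gives
\begin{equation}\label{eq-sup}
E^*:=\sup_\FF E=\sup_\HH E .
\end{equation}
The class $\HH$ is nonempty, since it contains disjoint unions of handlebodies. It usually contains infinitely many topological types, so attainment requires a compactness argument. We will use the fact that the nearest-point retraction onto a closed convex subset of $\Hy^3$ is 1-Lipschitz.

\begin{lemma}[Finiteness]\label{lem-finite}
There is a constant $C=C(\Sigma,\gamma)$ such that $\int_\Sigma H_0\,d\sigma\le C$ for all $(M,g_0)\in\HH$. In particular, $E^*<\infty$.
\end{lemma}

\begin{proof}
Cover $\Sigma$ by finitely many embedded geodesic disks of radius at most $1$. Lift one of them, $P$, to the boundary of the convex set $\widetilde M\subset\Hy^3$ that covers the adjacent component of $M$. The parallel surface $P_1$ at distance $1$ has area
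\[
\int_P\big(\cosh^21+H_0\cosh1\sinh1+(K+1)\sinh^21\big)d\sigma\ge\int_PH_0\,d\sigma .
\]
It lies in a closed ball $B$ of radius $2$. It also lies on the boundary of the convex set $Q$ obtained by intersecting $B$ with the closed 1-neighborhood of $\widetilde M$. The retraction onto $Q$ maps $\p B$ onto $\p Q$, so $|P_1|\le4\pi\sinh^22$. Sum over the disks.
\end{proof}

We recall the geometry of a hyperbolic tube of radius $r$ about a closed geodesic of length $\ell$. Its boundary is a flat torus with meridian of length $2\pi\sinh r$, and
\begin{equation}\label{eq-tube}
\text{area}=a=\pi\ell\sinh2r,\qquad H=2\coth2r,\qquad\text{volume}=\tfrac12a\tanh r .
\end{equation}
Conversely, every flat torus with a chosen primitive closed geodesic bounds a tube having that geodesic as meridian. The length of the geodesic determines $r$, and the second generator of the lattice determines the length and the twist of the core.

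\begin{lemma}[No short geodesics]\label{lem-systole}
There are $\eta,\ell_1>0$, depending only on $(\Sigma,\gamma)$, with the following property. If $(M,g_0)\in\HH$ and $E(M,g_0)>E^*-\eta$, then $\widehat M$ has no closed geodesic shorter than $\ell_1$.
\end{lemma}

\begin{proof}
By the Margulis lemma \cite{Mey}, there is a universal $a_0>0$ such that the tube of radius $r$ about a sufficiently short primitive closed geodesic is embedded whenever $\pi\ell\sinh2r\le a_0$. Fix $d$ larger than the diameter of every component of $\Sigma$. Then fix $a>0$ such that $2e^{2d}a$ is less than $a_0$ and less than the area of every component of $\Sigma$.

Suppose that $\widehat M$ contains a primitive closed geodesic $c$ of small length $\ell$. By convexity, $c\subset M$. Let $U_\rho$ be the closed tube of radius $\rho$ about $c$, and define $r$ by $\pi\ell\sinh2r=a$. Then $r\to\infty$ as $\ell\to0$. For small $\ell$ we have $\pi\ell\sinh(2r+2d)\le2e^{2d}a$, so $U_{r+d}$ is embedded.

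We claim that $U_r\subset\Int M$. Otherwise some component $\Sigma'$ of $\Sigma$ meets $U_r$, and therefore lies in the interior of $U_{r+d}$. Being a closed surface in a solid torus, $\Sigma'$ bounds a compact region there. The outer side of $\Sigma'$ in $\widehat M$ is the noncompact end $\Sigma'\times(0,\infty)$. So the compact region lies on the inner side, and it is a component of $M$. Each outward normal ray from $\Sigma'$ leaves $U_{r+d}$, so the retraction onto this component maps $\p U_{r+d}$ onto $\Sigma'$. Thus $|\Sigma'|\le2e^{2d}a$, contrary to the choice of $a$.

The flat torus $\p U_r$ has area $a$, so it has a primitive closed geodesic of length at most $2\sqrt a$. Let $U'$ be the tube bounded by this torus with that geodesic as meridian. Its radius $r'$ is at most $r_1$, where $2\pi\sinh r_1=2\sqrt a$. For small $\ell$ we have $r_1<r$, and then $U'$ has larger boundary mean curvature than $U_r$ by \eqref{eq-tube}.

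Replace $U_r$ by $U'$ in $M$ and apply Lemma \ref{lem-smooth}. The resulting manifolds lie in $\FF$ and are unchanged near $\Sigma$. By the volume formula in \eqref{eq-tube},
\[
E^*\ge E(M,g_0)+a(\tanh r-\tanh r_1).
\]
Put $\eta=\frac12a(1-\tanh r_1)$. For sufficiently small $\ell$ the last term is at least $\eta$, which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Finiteness is Lemma \ref{lem-finite}. Suppose $(\Omega,g)$ is a maximizer, and choose $(M,g_0)\in\HH$ dominated by $\Omega$. Then
\[
E^*=E(\Omega,g)\le E(M,g_0)\le E^*,
\]
so $(\Omega,g)\in\HH$ by Proposition \ref{prop-rigid}. It remains to produce a maximizer.

By \eqref{eq-sup} there is a maximizing sequence in $\HH$. Its volumes are bounded, by Lemma \ref{lem-finite}. By Lemma \ref{lem-systole} and the absence of cusps, we may assume that the complete extensions have injectivity radius at least $\ell_1/2$. After passing to a subsequence, all terms induce the same partition of the components of $\Sigma$. Fix one part $\Sigma'$, and let $M^i$ be the component of the $i$th term that it bounds. It suffices to show that $E(M^i)$ is constant along a subsequence. Indeed, doing this for each part gives a maximizing sequence on which $E$ is constant.

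The closed 1-neighborhood $M^i_1\subset\widehat M^i$ has bounded volume, because $\Vol(M^i)$ and $\int H_0\,d\sigma$ are bounded and $\gamma$ is fixed. A packing argument then bounds the diameter of $M^i$. Choose base points in $M^i$. A subsequence of the $\widehat M^i$ converges smoothly, in the pointed sense, to a complete hyperbolic manifold $V$. Let $\phi_i$ be the corresponding almost isometric embeddings of exhausting subsets of $V$ into $\widehat M^i$.

Along a further subsequence, the sets $\phi_i^{-1}(M^i)$ converge in the Hausdorff sense to a compact set $Q\subset V$. The functions $\dist(\phi_i(\cdot),M^i)$ then converge locally uniformly to $\dist(\cdot,Q)$. Let
\[
p_i:\widehat M^i\setminus M^i=\Sigma'\times(0,\infty)\to(\Sigma',\gamma)
\]
be the projection. It is locally 1-Lipschitz, since $\gamma_t\ge\gamma$. By the Arzel\`a--Ascoli theorem, we may assume that $p_i\circ\phi_i$ converges uniformly on $\{\frac12\le\dist(\cdot,Q)\le2\}$.

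For large $i$ and $j$, the map $\Phi=\phi_j\circ\phi_i^{-1}$ is defined on $M^i_1$ and sends $\p M^i_1$ into $\widehat M^j\setminus M^j$. On $\p M^i_1$, the maps $p_j\circ\Phi$ and $p_i$ to $\Sigma'$ are uniformly close, and hence homotopic. Compose $\Phi$ with the retraction $\widehat M^j\to M^j$, and identify $M^i_1$ with $M^i$ by shrinking the collar. We obtain a map $(M^i,\Sigma')\to(M^j,\Sigma')$ whose restriction to $\Sigma'$ is homotopic to the identity. After a homotopy, the restriction is the identity.

Theorem \ref{thm-comp} now gives $E(M^i)\le E(M^j)$. Exchanging $i$ and $j$ gives equality, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ex}]
A connected member of $\HH$ is irreducible, and its fundamental group contains no $\mathbb Z^2$. So it is a ball if its boundary is a sphere, and a solid torus if its boundary is a torus. Part (a) follows from Theorems \ref{thm-main} and \ref{thm-LS}.

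Let $\gamma$ be flat. For each choice of meridian there is a tube bounded by $(\Sigma,\gamma)$, and by uniqueness these tubes exhaust $\HH$. If the meridian has length $\mu=2\pi\sinh r$, then \eqref{eq-tube} gives
\[
E=|\Sigma|\,(2\coth2r-\tanh r)=|\Sigma|\coth r=|\Sigma|\sqrt{1+4\pi^2/\mu^2}.
\]
This is largest exactly when $\mu=\lambda$. Rescaling gives (b).
\end{proof}

\section{Application to mass}\label{sec-mass}

\begin{proof}[Proof of Theorem \ref{thm-mass}]
Since $(M,g_0)$ is a maximizer,
\[
8\pi\,\m_1(\Sigma;\Omega)=E^*-\Big(\int_\Sigma H_g\,d\sigma-2\Vol(\Omega,g)\Big).
\]
This proves (a). By \eqref{eq-EV}, the right side is at least $E^*-E(\Omega,g)\ge0$. This proves (b), and shows that $(\Omega,g)$ is a maximizer if the mass vanishes. Conversely, a maximizer is hyperbolic, so it gives equality in \eqref{eq-EV} and has zero mass.

For the final assertion, Theorem \ref{thm-comp} gives nonnegativity in the same way, and shows that $g$ is hyperbolic if the quantity vanishes. Conversely, a hyperbolic $g$ with $K>-1$ and $H_g\ge0$ has strictly convex boundary by the Gauss equation. Theorem \ref{thm-comp} then applies in both directions, so $E(\Omega,g)=E(\Omega,g_0)$.
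\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inf}]
Let $\zeta$ be the cutoff function from the proof of Proposition \ref{prop-ineq}. Put $k=h$ on $M_T$ and $k=\zeta(t-T)h$ on $\Sigma\times[T,T+1]$. For large $T$, $g_0+k$ is a metric on $M_{T+1}$ that equals $g_0$ near the boundary. Theorem \ref{thm-comp} gives
\[
I(M_{T+1},g_0+k)\ge\Vol(M_{T+1},g_0).
\]
The part of the left side over $M_T$ is at most $\Vol(M_T,g)$, because $R(g)\ge-6$. On $\Sigma\times[T,T+1]$,
\[
R(g_0+k)+6=\dv(\dv k-d\tr k)+2\tr k+O(e^{-2\tau T}),
\]
and $dV_{g_0+k}=(1+\frac12\tr k+O(e^{-2\tau T}))\,dV_{g_0}$. The terms in $\tr k$ cancel in the integrand of $I$, which becomes
\[
\Big(1-\tfrac14\dv(\dv k-d\tr k)+O(e^{-2\tau T})\Big)dV_{g_0}.
\]
The divergence theorem now yields
\begin{multline*}
\Vol(M_T,g)-\Vol(M_T,g_0)+\frac14\int_{\p M_T}(\dv h-d\tr h)(\p_t)\,d\sigma\\
\ge-Ce^{(2-2\tau)T}.
\end{multline*}
Since $\tau>1$, the right side tends to zero.
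\end{proof}

\end{document}
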